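# Motivic surfaces in the exceptional Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each of the types E₆ and E₇ we construct a Hodge-generic surface in a Shimura variety of that type, over which the canonical variation of Hodge structure is a direct summand of the cohomology of a smooth projective family. It follows that Hodge-generic motivic points are dense in these Shimura varieties. The proof uses a new general criterion: isolated points of higher-rank cohomology jump loci of a curve are of geometric origin.

## 1. Introduction

### What was known

Serre asked whether exceptional groups occur as motivic Galois groups [Se1, 8.8]. For groups over an algebraically closed field, interpreted as ℓ-adic monodromy groups or Mumford–Tate groups, the answer is now yes. The cases are due to:

- Dettweiler–Reiter [DR] for G₂;
- Yun [Y] for E₇ and E₈;
- Boxer–Calegari–Emerton–Levin–Madapusi Pera–Patrikis [B+] for E₆, and Krämer–Litt–Maculan [KLM] for E₆ in families;
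- Guralnick–Lübeck–Yu [GLY] together with Færgeman [Fæ] for F₄.

An older problem prescribes the Hodge type as well as the group. Deligne hoped that every Shimura variety with rational weight parametrizes motives [D2]. This is known for Shimura varieties of abelian type [Mi]. For types E₆ and E₇, the Hodge-generic Hodge structures cannot be obtained from abelian varieties [D2]. Gross asked for a geometric realization of the E₇ variation with Hodge numbers (1,27,27,1) [Gr].

The canonical local systems on these Shimura varieties are de Rham [DLLZ], but they are not known to be of geometric origin; see [KLM, §1.2]. To my knowledge, not one Hodge-generic point of an exceptional Shimura variety was known to come from geometry.

### Results

Let (**G**,X) be a Shimura datum with **G** adjoint. Write Sh for its Shimura variety at a neat level, and 𝔸 for the ℚ-variation of Hodge structure (VHS) on Sh attached to the adjoint representation.

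**Theorem A.** *For each of the types E₆ and E₇ there are a Shimura datum (**G**,X), with **G** absolutely simple and adjoint of that type over ℚ, a smooth connected surface S over ℚ̄, and a morphism φ: S → Sh over ℚ̄, with the following properties.*

1. *The image φ(S) has dimension two, and the monodromy of φ\*𝔸 is Zariski dense in **G**.*
2. *There are a smooth projective morphism g: 𝒴 → S over ℚ̄ and an integer m such that φ\*𝔸 is a direct summand of the ℚ-VHS R^{2m}g_\*ℚ(m).*

The real groups are E₆₍₋₁₄₎ and E₇₍₋₂₅₎. The Hodge numbers are (16,46,16) and (27,79,27).

**Corollary B.**

1. *Fix a prime ℓ. In each of these two Shimura varieties there is a set of ℚ̄-points, dense in the complex topology, with the following properties. The Mumford–Tate group is **G**. The canonical ℓ-adic Galois representation has open image in **G**(ℚ_ℓ). The Hodge structure and the Galois representation are direct summands of H^{2m}(Y)(m) for a smooth projective variety Y over a number field.*
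2. *There is a curve on which Gross's real VHS with Hodge numbers (1,27,27,1) has monodromy Zariski dense in E₇ and is a direct summand of a Tate twist of the cohomology of a smooth projective family.*

I do not prove geometric origin over the whole Shimura varieties, which have dimensions 16 and 27. Nor do I prove that the projectors onto these summands are algebraic cycles.

An irreducible complex local system is *of geometric origin* if, on a dense open set, it is a summand of Rⁱf_\*ℂ for some smooth projective f. The varieties in Theorem A come from the following criterion.

Let C be a smooth projective complex curve of genus at least two. For a variety Y, a morphism p: Y → Cⁿ and a local system τ on C, put

$$h_p(\tau)=\sum_i \dim H^i_c\big(Y,\;p^*(\tau\oplus\tau^\vee)^{\boxtimes n}\big).$$

**Theorem C.** *Let σ be an irreducible local system of rank d on C. Suppose that for some p₁,…,p_k it is an isolated point of*

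$$\{\tau : h_{p_i}(\tau)=h_{p_i}(\sigma)\text{ for all } i\}$$

*in the moduli space of irreducible local systems of rank d. Then σ is of geometric origin.*

By semicontinuity, this covers irreducible isolated points of the usual jump loci. In rank one, such points are torsion by Simpson [Si]. In higher rank the statement is of the kind conjectured by Simpson and by Budur–Wang [BW]. We deduce from it:

**Theorem D.** *Let V be an irreducible local system on a dense open subset j: U ⊂ ℙ¹, with quasi-unipotent local monodromy. Let 𝔤 ⊂ End V be the Lie algebra of its algebraic monodromy group. If H¹(ℙ¹, j_\*𝔤) = 0, then V is of geometric origin.*

This statement is due to Færgeman [Fæ]. The version of his proof known to me relies on forthcoming work in tamely ramified geometric Langlands. The proof below uses only the unramified theory for GL_d.

For Theorem A we build two rigid local systems on ℙ¹ minus four points, each by gluing two hypergeometric systems (§4). We then compute their Hodge types by letting the curve break into two pieces (§5).

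## 2. Proof of Theorem C

The idea of splitting a summand off a delta sheaf by the spectral action is Færgeman's. We combine it with Schur functors that cut out jump loci, in the spirit of the Rankin–Selberg vanishing in [FGV].

### Geometric complexes

All sheaf functors are derived. For a complex variety Z, let D_geo(Z) ⊂ D^b_c(Z,ℂ) be the thick subcategory generated by the objects f_!ℂ_Y, for all morphisms f: Y → Z. These categories are stable under f\*, f_! and ⊗. Resolution of singularities and induction on dimension give:

**(2.1)** Each f_!ℂ_Y lies in the thick subcategory generated by one object f′_\*ℂ_{Y′}, with Y′ smooth (possibly disconnected) and f′ projective.

Hence D_geo is stable under Verdier duality, and so under all six operations.

Say that an irreducible local system *occurs* in a complex on a curve if it is a constituent of a cohomology sheaf over some dense open set. By (2.1) and Deligne's semisimplicity theorem [D1], anything that occurs in an object of D_geo is of geometric origin. Conversely, a local system of geometric origin on C lies in D_geo(C), by the decomposition theorem.

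Let Bun be the stack of rank d vector bundles on C, and D(Bun) its derived category of D-modules. Call an object on Bun × Cⁿ *geometric* if its pullback to every smooth chart of finite type is regular holonomic and lies in D_geo. Direct summands of geometric objects are geometric. For a point y: Spec ℂ → Bun, the object y_!ℂ is geometric.

### Input from geometric Langlands

Let LS be the derived stack of rank d connections on C, and ℰ ∈ QCoh(LS) ⊗ D(C) the universal connection. We use three facts.

**(L1)** QCoh(LS) acts on D(Bun). The objects ℰ and ℰ^∨ act by the Hecke functors D(Bun) → D(Bun × C) of elementary modifications [Ga, Cor. 4.5.5]. We write ⋆ for the action.

**(L2)** A nonzero perfect complex acts by a nonzero functor. This follows from the QCoh(LS)-linear equivalence D(Bun) ≃ IndCoh_Nilp(LS) of [GLC].

**(L3)** D(Bun) is compactly generated, and compact objects are bounded and coherent on smooth charts of finite type [DG].

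The Hecke correspondences in (L1) are projective bundles. So these Hecke functors preserve geometric objects.

### The proof

**Step 1: a perfect complex supported at σ.** For p: Y → Cⁿ, let

$$K_p=R\Gamma_{dR}\big(C^n,\;(\mathcal E\oplus\mathcal E^\vee)^{\boxtimes n}\otimes p_!\mathbb C_Y\big)\in \mathrm{QCoh}(LS).$$

It is perfect, because Cⁿ is proper and p_!ℂ_Y is a bounded coherent complex of D-modules. Up to shift, its fibre at τ is the cohomology defining h_p(τ). By (L1), K_p acts by applying n Hecke functors, tensoring with p_!ℂ_Y, and pushing forward along Cⁿ. So K_p preserves geometric objects.

Let a(τ) and b(τ) be the total even and odd dimensions of the fibre at τ. The difference a − b is constant. Let λ be the rectangular partition with a(σ) rows and b(σ) columns.

The Schur functor S_λ kills a super vector space of dimension (a|b) exactly when λ contains the box (a+1, b+1) [BR]. For our λ this means a < a(σ) and b < b(σ). Therefore

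$$\operatorname{Supp} S_\lambda(K_p)=\{\tau: h_p(\tau)\ge h_p(\sigma)\}.$$

As a summand of a tensor power of K_p, the complex S_λ(K_p) preserves geometric objects.

Let K be the tensor product of these complexes for p₁,…,p_k. Each h_{p_i} is upper semicontinuous. So the hypothesis, transported by the analytic Riemann–Hilbert isomorphism, says that σ is isolated in Supp K. It is a closed point of LS because it is irreducible. Thus K has a nonzero perfect direct summand K_σ supported at σ, and K_σ preserves geometric objects.

**Step 2: a nonzero geometric object.** By (L2) and (L3), there is a compact F with K_σ^∨ ⋆ F ≠ 0. This object is compact, since K_σ is dualizable. A nonzero bounded coherent complex of D-modules has a nonzero !-fibre at some closed point, by generic freeness and Kashiwara's lemma. Choose such a point y. Then

$$\operatorname{RHom}(K_\sigma\star y_!\mathbb C,\,F)=y^!(K_\sigma^\vee\star F)\neq0 .$$

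So Q = K_σ ⋆ y_!ℂ is nonzero, and it is geometric.

**Step 3: extracting σ.** The object ℰ ⋆ Q on Bun × C is geometric. It is nonzero, because 𝒪_LS is a summand of ℰ_x^∨ ⊗ ℰ_x for any x ∈ C. So for some y′ its !-restriction M to {y′} × C is a nonzero object of D_geo(C).

The stack LS is quasi-smooth, so K_σ has bounded coherent cohomology. Hence K_σ is a finite extension of shifts of line bundles on the residual gerbe B𝔾_m of σ. On B𝔾_m × C, the connection ℰ is the external product of a line bundle with σ.

It follows that M is a finite extension of objects of the form (complex of vector spaces) ⊗ σ. So every simple constituent of its cohomology is σ. Since M ≠ 0, the local system σ occurs in M and is of geometric origin. ∎

## 3. Proof of Theorem D

Convergence of local systems will mean convergence of monodromy matrices in suitable bases.

**Lemma 3.1.** *Let A_ν → A be representations of a finitely generated group. Suppose that A = ⊕A_j with each A_j irreducible, and that dim End A_ν = dim End A. Then for large ν we have A_ν = ⊕A_{j,ν}, with A_{j,ν} irreducible and with the projectors converging to those of A.*

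*Proof.* The spaces End A_ν are kernels of converging linear maps and have constant dimension. So they converge to End A. Choose an element of End A acting by distinct scalars on the A_j. Approximate it by elements of End A_ν and take spectral projectors. Irreducibility is an open condition. ∎

We may assume that V has rank at least two, that U = 𝔸¹ ∖ Σ, and that V is unramified at ∞. Let ρ be its monodromy representation and G the Zariski closure of the image. The group G is reductive.

**Step 1: removing Jordan blocks.** We use Katz's middle convolution MC_χ. It preserves irreducibility and has inverse MC_{χ⁻¹}. The local monodromy of its output is determined by that of its input [K, Ch. 6]; the formulas are collected in [DR, Prop. 1.2.1].

Suppose that the input has no eigenvalue 1 at ∞, and that χ avoids a finite set. The formulas then say the following. At finite points, the Jordan blocks with eigenvalue 1 shrink by one. All other blocks keep their sizes, and all new blocks have size one.

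If there is a block of size greater than one at s ∈ Σ, twist by a rank one system of finite order so that its eigenvalue becomes 1. Adjust the twist at another point of Σ so that no eigenvalue at ∞ is 1. Then apply MC_χ for a suitable χ of finite order. This lowers the sum of (size − 1) over all blocks, and the monodromy at ∞ stays semisimple.

Repeating this, we reach an irreducible W on U whose local monodromies have finite order. Let Ψ be the inverse sequence of operations, so that Ψ(W) = V.

The operation Ψ is defined on all irreducible W′ with the same local monodromy as W, and it is injective on isomorphism classes. It is also continuous. Indeed, a fibre of MC_χ is the image of a map H¹_c → H¹, and all the dimensions involved depend only on the local monodromy.

Choose a Galois cover π: C → ℙ¹ of genus at least two, étale over U, such that π\*W extends to C. Let σ be an irreducible summand of this extension. Then W is a summand of the semisimple local system π_\*σ|_U.

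**Step 2: a fixed correspondence.** There is a variety Z with a map (p,q): Z → C × 𝔸¹ having the following property. Whenever W′ as above is a summand of π_\*τ|_U, the system Ψ(W′) occurs in q_!p\*τ.

To construct Z, start with π⁻¹(U). For a twist, pull back to the cyclic cover of U that trivializes it. For MC_χ with χ of order e, replace Z by

$$\{(z,y,w)\in Z\times\mathbb A^1\times \mathbb G_m:\ w^e=y-q(z)\},$$

mapping to 𝔸¹ by y. This works because !-convolution with a Kummer sheaf is exact on perverse sheaves and has middle convolution as a quotient [K, Ch. 2].

By (2.1) and the projection formula, we may replace Z by a smooth projective Y with a map (p,q): Y → C × ℙ¹. Add to Y a component equal to C, mapped by (id, π). Let U′ ⊂ U be a dense open set over which q is smooth, and put

$$B(\tau)=\bigoplus_k R^kq_*p^*(\tau\oplus\tau^\vee)\big|_{U'} .$$

This local system is self-dual. It has π_\*τ as a summand and Ψ(W′) as a constituent.

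The system B(σ) is semisimple. This follows from Sabbah's theorem [Sa, Main Theorem 1]: the perverse direct images of a semisimple local system under a morphism of smooth projective varieties are semisimple.

**Step 3: σ is isolated.** Since GL(V)/G is affine, there is a vector v with closed orbit and stabilizer G in a finite sum of spaces V^{⊗a} ⊗ (V^∨)^{⊗b}. Choose m₀ ≥ 2 at least as large as all these a + b.

For the maps in Theorem C, take one fibre Y_y → C with y ∈ U′, and the fibre powers Y^m_{U′} → C^m for m ≤ m₀. Let τ_ν → σ be a sequence on which the corresponding functions h take the same values as at σ. We show that τ_ν ≅ σ along a subsequence.

The condition for Y_y says that the ranks of the direct images are constant for large ν. So B(τ_ν) → B(σ).

Since U′ is an affine curve, the condition for Y^m_{U′} fixes dim H¹_c + dim H²_c of B(τ_ν)^{⊗m}. The Euler characteristic is also fixed. By self-duality, the invariants of B(τ_ν)^{⊗m} therefore have constant dimension. By upper semicontinuity, the same holds for any summand cut out by converging projectors.

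Lemma 3.1, applied to π_\*τ_ν, gives irreducible summands W_ν → W. Their local monodromies have bounded finite order, so they are eventually conjugate to those of W. Hence V_ν = Ψ(W_ν) converges to V and has the same local monodromy as V.

Now apply Lemma 3.1 to B(τ_ν). By Step 2, V_ν is one of the irreducible summands. Along a subsequence it is always the same one, and traces show that its limit is V. So the invariants of V_ν^{⊗a} ⊗ (V_ν^∨)^{⊗b} have constant dimension for a + b ≤ m₀. Thus the monodromy ρ_ν of V_ν fixes vectors v_ν → v.

By Luna's slice theorem [L], the stabilizer of v_ν is conjugated into G by elements tending to 1. We may therefore assume that ρ_ν takes values in G.

Consider the scheme of homomorphisms π₁(U) → G whose local monodromies are GL(V)-conjugate to those of ρ. Its tangent vectors at ρ are 𝔤-valued cocycles that are coboundaries in End V at each puncture. They are then also local coboundaries in 𝔤, because 𝔤 is a G-summand of End V. Since H¹(ℙ¹, j_\*𝔤) = 0, they are global coboundaries.

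So the orbit of ρ is open in this scheme, and V_ν ≅ V for large ν. Then W_ν ≅ W. By Frobenius reciprocity, τ_ν is one of the finitely many summands of π\*W. Hence τ_ν ≅ σ for large ν.

By Theorem C, σ is of geometric origin. Since V occurs in q_\*p\*σ, so is V. ∎

## 4. Two rigid local systems

Let G be the complex adjoint group of type E₆ or E₇, with Lie algebra 𝔤 and maximal torus T. We use the following models, in which the indices within a root are distinct.

- **E₆.** Lie T = {(v₁,…,v₆; w₁,w₂) : Σv = Σw} modulo (1,…,1; 3,3). The roots are vᵢ − vⱼ, ±(w₁ − w₂) and vᵢ + vⱼ + v_l − w_k.
- **E₇.** Lie T = {(v₁,…,v₆; w₁,w₂,w₃) : Σv = Σw} modulo (1,…,1; 2,2,2). The roots are vᵢ − vⱼ, w_k − w_l and ±(vᵢ + vⱼ − w_k).

For integers with Σv ≡ Σw mod N, let [v;w]_N ∈ T be the element on which each root α takes the value exp(2πi·α(v;w)/N).

### The data

We choose δ ∈ T and two subsystems R₁, R₂ of type A. The roots of each are written εⱼ − ε_k. For R₁ we take εⱼ = vⱼ. The system R₂ = {±r₁, ±r₂, ±r₃} has type A₂, with

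$$r_1=\varepsilon_2-\varepsilon_3,\qquad r_2=\varepsilon_3-\varepsilon_1,\qquad r_3=\varepsilon_1-\varepsilon_2 .$$

| | E₆ | E₇ |
|---|---|---|
| N | 12 | 42 |
| δ | [6,2,10,1,5,0; 8,4]₁₂ | [1,29,37,23,25,11; 6,12,24]₄₂ |
| R₁ | A₄ on v₁,…,v₅ | A₅ on v₁,…,v₆ |
| r₁ | v₃+v₄+v₆−w₁ | v₁+v₂−w₁ |
| r₂ | v₂+v₅+v₆−w₂ | v₃+v₄−w₂ |
| r₃ | v₁−v₆ | v₅+v₆−w₃ |
| b⁽¹⁾ | (6,2,10,1,5) | (1,29,37,23,25,11) |
| a⁽¹⁾ | (0,4,4,8,8) | (6,12,18,24,30,36) |
| b⁽²⁾ | (1,7,4) | (30,18,36) |
| a⁽²⁾ | (0,9,3) | (28,14,0) |

Fix i ∈ {1,2}, write (a,b) = (a⁽ⁱ⁾, b⁽ⁱ⁾), and put ζ = exp(2π√−1/N). Let ι: SL_n → G be the homomorphism attached to Rᵢ, with image Mᵢ and Lie algebra 𝔪ᵢ.

The table shows that δ acts on Mᵢ as conjugation by D = diag(ζ^{bⱼ}). Modulo N, the bⱼ are distinct and disjoint from the a_k, and Σa = Σb.

There is a transvection u = 1 + ξηᵀ such that Du has eigenvalues ζ^{a_k}, and it is unique up to diagonal conjugation. Indeed,

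$$\frac{\det(X-Du)}{\det(X-D)}=1-\sum_j\frac{\zeta^{b_j}\,\xi_j\eta_j}{X-\zeta^{b_j}} .$$

This determines the products ξⱼηⱼ. They are nonzero because a and b are disjoint, and they sum to zero because Σa = Σb.

Put uᵢ = ι(u) and xᵢ = δuᵢ. For small t > 0, let U_t = ℙ¹ ∖ {0,t,1,∞}. Choose standard loops with γ₀γ_tγ₁γ_∞ = 1, the first two inside the circle |z| = 1/2 and the last two outside. Define ρ: π₁(U_t) → G by

$$(\gamma_0,\gamma_t,\gamma_1,\gamma_\infty)\longmapsto(x_1,\;u_1^{-1},\;u_2,\;x_2^{-1}).$$

Then ρ(γ₀γ_t) = δ, and the local monodromies are quasi-unipotent.

**Lemma 4.1.** *The Zariski closure of ⟨δ,uᵢ⟩ has identity component Mᵢ. The image of ρ is Zariski dense in G.*

*Proof.* A D-stable subspace of ℂⁿ is a coordinate subspace, and all ξⱼηⱼ are nonzero. So ⟨D,u⟩ is irreducible. Let H be the closed subgroup generated by the D-conjugates of u. It is connected.

The transvection u acts nontrivially on exactly one irreducible H-summand of ℂⁿ. So these summands are pairwise non-isomorphic, and D permutes them cyclically. If there were more than one, b would be invariant under a nonzero translation. This is false in all four cases.

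Thus H is connected, irreducible and contains a transvection. So it is SL_n or Sp_n [BH, §6].

The symplectic case requires n = 6. Then D and Du would be similitudes with the same multiplier, so some map x ↦ c − x would preserve both a and b. Preserving a forces c = 0. But 1 belongs to b and −1 does not. Hence H = SL_n.

The Lie algebra generated by 𝔪₁ and 𝔪₂ contains the root spaces for R₁ and for the W(R₁)-orbits of ±r₁, ±r₂, ±r₃. These are all the roots except the w_k − w_l, each of which is a sum of two of them. So 𝔪₁ and 𝔪₂ generate 𝔤. ∎

**Lemma 4.2.** *We have H¹(ℙ¹, j_\* Ad ρ) = 0.*

*Proof.* By density, H⁰ = H² = 0. By the Euler characteristic formula, it suffices to show that the centralizer dimensions of the four local monodromies sum to at least 2 dim G.

The uᵢ are root elements. Their centralizers have dimension 56 in E₆ and 99 in E₇.

The semisimple part of xᵢ is Mᵢ-conjugate to δ·ι(diag(ζ^{aⱼ−bⱼ})). For i = 1, this replaces b⁽¹⁾ by a⁽¹⁾ in the coordinates of δ. For i = 2, it adds to those coordinates

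- r₁^∨ − r₃^∨ = (−1,0,1,1,0,2; 1,2) in E₆;
- −4r₁^∨ + 2r₂^∨ = (−4,−4,2,2,0,0; 2,−4,−2) in E₇.

The next table gives the resulting elements and counts the pairs ±α of roots trivial on them. The three terms count roots involving only v, only w, and both.

| | semisimple part | pairs of roots | centralizer dimension |
|---|---|---|---|
| E₆, x₁ | [0,1,1,2,2,0; 2,1]₃ | 3+0+6 | 24 |
| E₆, x₂ | [1,0,3,0,1,0; 1,0]₄ | 4+0+7 | 28 |
| E₇, x₁ | [1,2,3,4,5,6; 1,2,4]₇ | 0+0+6 | 19 |
| E₇, x₂ | [1,0,1,0,0,2; 0,0,1]₃ | 4+1+16 | 49 |

In the last three rows the a_k are distinct, so xᵢ is semisimple.

In the first row the centralizer has type A₂³. The unipotent part of x₁ lies in the SL₂'s of v₂ − v₃ and v₄ − v₅, which belong to different factors. A transvection in SL₃ has a class of dimension 4. So the centralizer of x₁ has dimension at least 24 − 8 = 16.

Finally,

$$16+28+2\cdot56=2\cdot78,\qquad 19+49+2\cdot99=2\cdot133 .\qquad∎$$

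**Lemma 4.3.** *The character of Ad ρ takes values in E, where E = ℚ(i) for E₆ and E = ℚ(√−7) for E₇.*

*Proof.* The simple roots of R₁ and R₂ together generate the root lattice, so they form a basis of it. Hence T can conjugate u₁ and u₂ independently. Therefore the data in the first table determine ρ up to conjugacy.

An automorphism of ℂ over E multiplies the parameters by a unit modulo N. These units are generated by 5 for E₆ and by 23 for E₇. In each case we exhibit a Weyl group element with the same effect. Note that the multiset a⁽¹⁾ is stable under these units.

*Type E₆.* Multiplication by 5 acts on δ as the permutation (v₂v₃)(v₄v₅)(w₁w₂). This preserves R₁, and acts on R₂ by (ε₁,ε₂,ε₃) ↦ (−ε₂,−ε₁,−ε₃). Correspondingly, 5b⁽²⁾ = (−7,−1,−4), and 5a⁽²⁾ = −a⁽²⁾ as multisets.

*Type E₇.* Multiplication by 23 acts on δ as (v;w) ↦ (v₄,v₃,v₆,v₅,v₂,v₁; w₂,w₃,w₁). This preserves R₁ and permutes the εⱼ of R₂ cyclically. Correspondingly, 23b⁽²⁾ = (18,36,30), and the multiset a⁽²⁾ is stable.

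So every conjugate of ρ over E is isomorphic to ρ. ∎

## 5. Proof of Theorem A

We use four standard facts about polarized variations.

**(H1)** For an integral VHS H on a smooth variety, the Lie algebra of the algebraic monodromy group is semisimple and is a sub-VHS of End H [D1, §4.2], [A].

**(H2)** A VHS extends across a normal crossings divisor around which its monodromy is trivial [Sc, §4].

**(H3)** An irreducible local system on a smooth variety carries at most one complex VHS, up to shift [D3, Prop. 1.13].

**(H4)** Consider an irreducible hypergeometric system with eigenvalues exp(2πiαⱼ) at 0, eigenvalues exp(−2πiβⱼ) at ∞, and a pseudo-reflection at 1, where αⱼ, βⱼ ∈ [0,1). It carries a complex VHS. If the αⱼ are distinct, then up to a common shift the j-th eigenline of the nearby cycles at 0 has Hodge degree

$$\#\{k:\alpha_k\le\alpha_j\}-\#\{k:\beta_k\le\alpha_j\}.$$

This is [Fe, Theorem 3(a)].

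### Step 1: a family over a surface

Let ℳ = {(t,z) : t ≠ 0,1 and z ≠ 0,t,1} be the family of the curves U_t. By Lemmas 4.1 and 4.2 and Theorem D, Ad ρ is of geometric origin.

Apply this for a transcendental t. Spread the resulting family out over a ℚ̄-variety dominating the t-line, and restrict to a curve in that variety. After shrinking, we obtain the following over ℚ̄:

- a smooth connected curve B, finite étale over a dense open subset of the t-line;
- a dense open subset S ⊂ ℳ_B, topologically locally trivial over B;
- a smooth projective morphism f: Y → S and a local system H = R^m f_\*ℚ.

On each fibre of S → B, the system H_ℂ contains a transport of Ad ρ along a path in the t-line. Such paths can be moved off the omitted points and then lifted to B. So on some fibre with t > 0 small, H_ℂ contains Ad ρ itself.

### Step 2: a rational variation of Lie algebras

Let 𝔫 ⊂ End H be the Lie algebra of the monodromy along that fibre. It is an ideal in the monodromy Lie algebra over S, so it is semisimple. Restriction to the summand Ad ρ maps 𝔫_ℂ onto ad 𝔤. Let 𝔞 be the simple ideal of 𝔫_ℂ that maps isomorphically. As a representation of the fundamental group of the fibre, 𝔞 is Ad ρ.

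By (H1), the circle group defining the Hodge structure acts on the full monodromy Lie algebra. The circle is connected, so it preserves every simple ideal, including 𝔞 and its complex conjugate.

We claim that 𝔞 is defined over ℚ. Distinct simple ideals of 𝔫_ℂ are non-isomorphic as 𝔫_ℂ-modules. So Lemma 4.3 shows that 𝔞 is stable under Aut(ℂ/E).

Let θ be conjugation by the Weil operator. The polarization gives tr(x·θx̄) < 0 for all nonzero x ∈ 𝔞. Distinct simple ideals are orthogonal for the trace form, so 𝔞 equals its complex conjugate. Since E is imaginary quadratic, the claim follows. The same inequality shows that θ is a Cartan involution of 𝔞_ℝ.

After a finite cover of B, the group π₁(S) preserves 𝔞 and acts on it by inner automorphisms. We obtain a ℚ-VHS of Lie algebras 𝔞_ℚ ⊂ End H. It is a direct summand of End H ≅ H ⊗ H(m), and hence of R^{2m}g_\*ℚ(m) for g: Y ×_S Y → S.

Its monodromy around ℳ_B ∖ S is trivial, so by (H2) it extends to ℳ_B. Let **G** be the identity component of the automorphism group of a fibre of 𝔞_ℚ. It is a ℚ-form of G.

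### Step 3: the Hodge type

**Proposition 5.1.** *The variation 𝔞_ℚ has only the types (−1,1), (0,0) and (1,−1).*

*Proof.* Let n be a multiple of N and of the ramification indices of B over t = 0. For small ε > 0, put

$$\Omega=\{(s_1,s_2)\in\mathbb C^2:\ s_1^n\ne1,\ s_2^n\ne1,\ |s_1s_2|<\epsilon\}.$$

The formulas t = (s₁s₂)ⁿ and z = s₂ⁿ map the complement of the two axes to ℳ_B, along the branch of B chosen in Step 1. Note that t/z = s₁ⁿ.

*Extension across the axes.* A loop around s₁ = 0 fixes z and turns t around the origin n times. It acts on π₁(U_t) by conjugating γ₀ and γ_t by (γ₀γ_t)^{±n}, and it fixes γ₁ and γ_∞. Since δⁿ = 1, its monodromy centralizes ρ and is therefore trivial.

A loop around s₂ = 0 differs from this one by (γ₀γ_t)ⁿ, so its monodromy is also trivial. By (H2), the variation extends to Ω. It suffices to compute its Hodge grading at the origin, where the fibre is 𝔤.

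*Restriction to the axes.* On the sᵢ-axis, the local system is the pullback under sᵢ ↦ sᵢⁿ of a system on ℙ¹ ∖ {0,1,∞}. The local monodromies of that system at 0, 1, ∞ are

$$(\delta^{-1},\,u_1^{-1},\,x_1)\quad\text{for } i=1,\qquad(\delta,\,u_2,\,x_2^{-1})\quad\text{for } i=2 .$$

These are the inner and outer halves of ρ.

By Lemma 4.1 and (H1), 𝔪ᵢ is a sub-VHS on the sᵢ-axis. As a local system it is irreducible, and it consists of the traceless endomorphisms of a pulled-back hypergeometric system. The hypergeometric parameters are

$$(\alpha,\beta)=(-b^{(1)}/N,\,-a^{(1)}/N)\quad\text{for } i=1,\qquad(\alpha,\beta)=(b^{(2)}/N,\,a^{(2)}/N)\quad\text{for } i=2 .$$

By (H3), the Hodge grading of 𝔪ᵢ is the hypergeometric one. There is no shift, since both gradings respect the Lie bracket.

*The grading at the origin.* Using representatives in [0,N), define

$$\ell_j=\#\{k:a_k<b_j\}-\#\{k:b_k<b_j\}.$$

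The eigenlines of D at the origin are homogeneous, because the deck group acts by automorphisms of the Hodge structure. So by (H4), the root space of εⱼ − ε_k has degree ℓⱼ − ℓ_k for R₁, and degree −(ℓⱼ − ℓ_k) for R₂. The signs differ because negating the parameters reverses their cyclic order. The values are:

| | E₆ | E₇ |
|---|---|---|
| ℓ for R₁ | (0,0,1,1,1) | (0,0,1,1,1,0) |
| ℓ for R₂ | (1,0,1) | (2,2,1) |
| degrees of r₁, r₂, r₃ | (1,0,−1) | (−1,1,0) |
| μ | (0,0,1,1,1,1; 2,2) | (0,0,1,1,1,0; 1,1,1) |

The cocharacter μ in the last row induces exactly these degrees on R₁ and R₂. The Hodge grading is a Lie algebra grading, and 𝔪₁ and 𝔪₂ generate 𝔤. So the Hodge grading is the grading by μ.

From the lists of roots in §4, every root takes the value −1, 0 or 1 on μ. The number of roots with value 1 is 8 + 8 = 16 for E₆, and 9 + 9 + 9 = 27 for E₇. ∎

### Step 4: the map to the Shimura variety

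Let X be the **G**(ℝ)-conjugacy class of the homomorphism defining the Hodge structure on a fibre. Proposition 5.1 and the Cartan involution of Step 2 are Deligne's axioms for a Shimura datum. So (**G**,X) is one.

The monodromy preserves a lattice. On a finite étale cover ℳ′ of ℳ_B it therefore lies in a neat congruence subgroup. We get a period map φ: ℳ′ → Sh with φ\*𝔸 = 𝔞_ℚ. It is algebraic by Borel's theorem, and its monodromy is Zariski dense by Lemma 4.1.

Suppose that the closure Z of its image were a curve. A finite étale cover of Ω would then map to Z, and so would a finite cover of the s₁-axis. The monodromy on that axis is infinite, so this last map would be dominant. The monodromy on the axis would then be Zariski dense in G. But its closure has identity component M₁. Hence φ has two-dimensional image.

Finally, spread φ out to a family of maps ℳ′ → Sh parametrized by an irreducible ℚ̄-variety. All members have the same monodromy representation, so by (H3) they are equal. Thus φ is defined over ℚ̄.

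Replacing S by its preimage in ℳ′ completes the proof of Theorem A. ∎

## 6. Proof of Corollary B

**(1)** Choose a number field k over which S, f and φ are defined. The group π₁(S_k) acts on 𝔞_ℓ = 𝔞_ℚ ⊗ ℚ_ℓ through the canonical model of Sh.

It also acts on End H_ℓ and normalizes the geometric monodromy Lie algebra. After enlarging k, it preserves the simple ideal 𝔞_ℓ. This gives a second action.

The two actions agree on the geometric fundamental group. That subgroup is normal, and its image has trivial centralizer in Aut(𝔞_ℓ). So the two actions are equal. Thus at every point s ∈ S(ℚ̄), both the Hodge structure and the canonical Galois representation are summands of H^{2m}(Y_s × Y_s)(m).

The image of π₁(S_k) is open in **G**(ℚ_ℓ), because its Lie algebra is a nonzero ideal. By Hilbert irreducibility for ℓ-adic Lie groups [Se2, §10.6], some closed point s also has open Galois image.

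By functoriality of canonical models, an open subgroup of this image lies in the ℚ_ℓ-points of the Mumford–Tate group at s. So that group is **G**.

The Hecke translates of φ(s) are dense in Sh(ℂ). They have the same rational Hodge structure as φ(s), and the same Galois representation after a finite extension. ∎

**(2)** Take **G** of type E₇, with simply connected cover **G̃**, and restrict the variation to one curve U_t. The group π₁(U_t) is free, so the monodromy lifts to **G̃**(ℝ). Choose the lift of u₂ to be unipotent.

The 56-dimensional representation then gives Gross's real VHS V of weight 3 on U_t, with Zariski dense monodromy. By Theorem D, its local system is a summand of some H′ = Rⁱf′_\*ℝ over a dense open set.

By the theorem of the fixed part, M = Hom(V,H′) is a nonzero real Hodge structure, and V ⊗ M is a summand of H′ as a VHS. It remains to remove the factor M.

Call a real Hodge structure or variation *motivic* if it is a summand of a Tate twist of the cohomology of a smooth projective variety or family. This property is stable under tensor products and duals.

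The element u₂ acts on V with 12 Jordan blocks of size two and 32 of size one. So the limit mixed Hodge structure at z = 1 has graded pieces of dimensions 12, 32, 12 in weights 2, 3, 4. Moreover W₃ = ker(log u₂).

The element log u₂ is nonzero in gr_F^{−1}𝔤, and gr_F^{−1}𝔤 ≅ Hom(F³V, gr_F²V). So the line F³ is not contained in W₃. Therefore P = gr₃^W has only the types (2,1) and (1,2).

After a finite cover, some multiple of V has a polarizable rational structure. Hence so does a multiple of P. So P comes from an abelian variety and is motivic.

By Steenbrink's weight spectral sequence [St], the graded pieces of the limit of H′ are motivic. So P ⊗ M is motivic. Then so is M ⊂ (P ⊗ M) ⊗ P^∨, and finally so is V ⊂ (V ⊗ M) ⊗ M^∨. ∎
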